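\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}

\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\dv}{\operatorname{div}}
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\title[Lech's Inequality and Chow Stability]{Lech's Inequality and the Chow Stability of Varieties with Isolated Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

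\begin{abstract}
Mumford showed that the local rings of an asymptotically Chow semistable variety satisfy a strong form of Lech's inequality. We prove the converse in characteristic zero for canonically polarized normal surfaces, and for canonically polarized varieties of any dimension with isolated klt singularities. We reduce the problem to convex families of divisors. We then use the Frobenius map to find the second order term in a global Lech inequality, and show that this term controls every part of such a family that the local rings do not.
\end{abstract}
\maketitle

\section{Introduction}

Let $(R,\mathfrak m)$ be a Noetherian local ring of dimension $d$. Lech's inequality \cite[Theorem 3]{Lech} bounds the multiplicity of an $\mathfrak m$-primary ideal by its colength: $e(I)\leq d!\,\lambda(R/I)e(R)$. Huneke, Smirnov, and Validashti \cite{HSV} added lower order terms to the left side, and Nguyen and Walters \cite{NW} did the same for Buchsbaum-Rim and mixed multiplicities. On the right side, Huneke, Ma, Quy, and Smirnov \cite{HMQS} conjectured that for an isolated singularity $e(R)$ can be replaced by $1+\eps$ once the colength is large. Chen and Liu \cite{CL} recently proved this.

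The geometric reason for wanting to remove the factor $e(R)$ goes back to Mumford \cite{Mum}. He called $R$ \emph{semistable} if
$$e(J)\leq (d+1)!\,\lambda(R[[z]]/J)$$
for every ideal $J\subseteq R[[z]]$ of finite colength. He proved that if the embeddings of a projective variety by all large powers of an ample line bundle are Chow semistable, then its local rings are semistable \cite[Proposition 3.12]{Mum}. Shah \cite{Shah} studied this condition for surfaces. Ma and Smirnov \cite{MS} developed it in all dimensions and showed that, in characteristic zero, normal $\mathbb Q$-Gorenstein semistable singularities are log canonical.

This leaves the question of whether Lech's inequality is the only obstruction to stability when the canonical divisor is ample. Stability is known for stable curves \cite{Mum}, for surfaces with Du Val singularities by Gieseker \cite{Gie}, who worked with Hilbert points, and for manifolds by Donaldson \cite{Don}. Li \cite{Li} recently treated K3 surfaces with Du Val singularities. Some restriction on the singularities is needed even for orbifolds, which can be K-stable without being asymptotically Chow semistable; see Odaka \cite{Oda} and Wang and Xu \cite{WX}.

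We show that Mumford's condition is exactly the right restriction for all normal surfaces, and for isolated Kawamata log terminal (klt) singularities in every dimension. The ground field is algebraically closed of characteristic zero.

\begin{Th}\label{main}
Let $X$ be a normal projective variety of dimension $d\geq2$ with isolated singularities and ample $\mathbb Q$-Cartier canonical divisor. Let $L$ be a line bundle that is numerically a positive multiple of $K_X$. If $d\geq 3$, assume that $X$ is klt. Then the following are equivalent.
\begin{enumerate}
\item The local ring $\cO_{X,x}$ is semistable for every closed point $x$.
\item The embedding of $X$ by $L^k$ is Chow stable for all $k\gg0$.
\item The embedding of $X$ by $L^k$ is Chow semistable for all $k\gg0$.
\end{enumerate}
\end{Th}

In particular, the asymptotic stability of these varieties depends only on the analytic types of their singular points. Known local computations now give global results, for example the following.

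\begin{Th}\label{examples}
Let $X$ be a normal projective variety with ample $\mathbb Q$-Cartier canonical divisor, polarized by a multiple of $K_X$.
\begin{enumerate}
\item If $X$ has only isolated compound Du Val singularities, then it is as\-ymp\-tot\-i\-cal\-ly Chow stable. This includes all threefolds with Gorenstein terminal singularities.
\item If $X$ is a surface whose singular points are Du Val or of type $\frac1n(1,1)$, then it is asymptotically Chow stable if and only if every $n$ that occurs is at most $6$.
\end{enumerate}
\end{Th}

We do not treat non-isolated singularities, and we do not know whether the klt hypothesis can be removed when $d\geq3$.

The proof has four steps. In Section \ref{sec-red} we turn a destabilizing one-parameter subgroup into a convex family of divisors, and we use the local hypothesis on the members of small colength. In Section \ref{sec-smooth} we prove Lech type bounds on smooth varieties by reduction modulo $p$. The main one says that the first two terms of the Riemann-Roch formula bound the number of sections from above, uniformly over all birational models. In Section \ref{sec-sing} we apply these bounds on a resolution of $X$. After integrating over the family, the singular points contribute through their log discrepancies, as they do in Odaka's work on K-stability \cite{Oda}. In Section \ref{sec-main} we choose where to pass from the global estimate to the local one.

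\section{Preliminaries}\label{sec-prelim}

A \emph{divisor over} a normal projective variety $W$ of dimension $n$ is an $\mathbb R$-divisor $D$ on a resolution of $W$. We identify divisors with their pullbacks. Let $H^0(D)$ be the space of rational functions $f$ with $\dv f+D\geq0$, let $h^0(D)$ be its dimension, and put
$$V(D)=\lim_{q\to\infty}h^0(qD)/q^n.$$
Thus $V(D)=D^n/n!$ when $D$ is nef. We need the following properties of this function.

\begin{Th}\label{volume}
\begin{enumerate}
\item \cite[2.2.C]{Laz}, \cite{FKL} The limit exists, is a continuous function of the numerical class of $D$, and is multiplied by the degree under generically finite pullback.
\item \cite[Theorem 11.4.9]{Laz} The function $V^{1/n}$ is concave on the pseudoeffective cone.
\item \cite[Theorem A and Section 2]{BFJ} The function $V$ is continuously differentiable on the big cone. Denote its differential at $D$ by $s_D$. If $D$ is big, $D'-D$ is pseudoeffective, and $N$ is nef, then $0\leq s_D(N)\leq s_{D'}(N)$.
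\end{enumerate}
\end{Th}

Fix $X$ and $L$ as in \ref{main}, with $K_X\equiv\kappa L$. We write $L$ additively. Choose a log resolution $Y\to X$ obtained by blowing up over the singular points, with reduced exceptional divisor $E=E_1+\dots+E_r$, and write
$$K_Y=K_X+\sum_i(A_i-1)E_i.$$
Then $X$ is log canonical if all $A_i\geq0$, and klt if all $A_i>0$. For $u\in\mathbb R^r$ put $uE=\sum u_iE_i$. Fix an integer $a>0$ and an effective exceptional divisor $E'$ such that $aL$ is very ample on $X$, the sheaf $\cO_X(aL-K_X)$ is globally generated, $aL-E'$ is very ample on $Y$, and $aL-E'-K_Y$ is base point free.

The letter $C$ stands for a positive constant that depends only on these data and may change from line to line. The integer $k$ is always large. In Sections \ref{sec-prelim}, \ref{sec-red}, and \ref{sec-sing}, the letter $m$ denotes a positive integer congruent to $k$ modulo $a$. By Riemann-Roch,
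\begin{equation}\label{RR}
h^0(mL)=\Big(1-\frac{d\kappa}{2m}\Big)V(mL)+O(m^{d-2}).
\end{equation}

\begin{Def}
For a divisor $F$ over $X$, let $I(F)\subseteq\cO_X$ be the ideal sheaf of functions whose divisor is at least $F$. The \emph{colength of $F$ in degree $m$} is
$$\lambda_F(m)=h^0(mL)-h^0(X,I(F)\otimes\cO(mL)),$$
and $\partial\lambda_F(m)=\lambda_F(m)-\lambda_F(m-a)$. If $F$ is effective and $y>0$ is real, put
$$v_F(y)=V(yL)-V(yL-F),\qquad \nu_F(m)=\lambda_F(m)-v_F(m).$$
When the degree is omitted it is $k$. We also write $\beta_F=\lambda_F^{1-1/d}$.
\end{Def}

The number $v_F$ is the global analogue of $e(I)/d!$, so Lech's inequality corresponds to $\nu_F\geq0$. Since $X$ is normal, $\lambda_{F-uE}(m)=h^0(mL)-h^0(mL-F+uE)$ for every effective $F$ and every $u$.

Suppose $F$ is effective and $yL-F$ is big, and let $\xi=V(yL-F)/V(yL)$. By \ref{volume}(2) we have $y\,s_{yL-F}(L)\geq d\,\xi^{1-1/d}V(yL)$. Since $d\,\xi^{-1/d}\geq d+1-\xi$, this and \ref{volume}(3) give
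\begin{equation}\label{deriv}
0\leq v_F'(y)\leq (d-\xi)\frac{v_F(y)}y.
\end{equation}

The next lemma is a weak form of Macaulay's bound on Hilbert functions.

\begin{Lemma}\label{mac}
Let $Q$ be a graded quotient of the module $\bigoplus_mH^0(mL)$ over $\operatorname{Sym}H^0(aL)$. Then $\dim Q_{m+a}\leq(1+C/m)\dim Q_m$ for $m\geq C$. Consequently, for every $F$ the function $\lambda_F(m)$ is nondecreasing, and for $m\geq C$
$$\partial\lambda_F(m)\leq \frac Cm\lambda_F(m),\qquad \partial\lambda_F(m+a)\leq\Big(1+\frac Cm\Big)\partial\lambda_F(m).$$
If $F\leq G$, then $\partial\lambda_F(m)\leq\partial\lambda_G(m)$.
\end{Lemma}

\begin{proof}
As $k$ varies there are only $a$ such modules, and they are finitely generated. Passing to an initial module, it is enough to treat a quotient of a polynomial ring in $n$ variables by a monomial ideal. Let $h$ be its Hilbert function. A divisor of a standard monomial is standard, so summing over standard monomials $x^u$ gives
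$$(j+1)h(j+1)=\sum_{|u|=j+1}\sum_iu_i\leq\sum_{|u|=j}\sum_i(u_i+1)=(j+n)h(j).$$
For the rest, $\lambda_F$ is the Hilbert function of a quotient $Q_F$. A general $x\in H^0(aL)$ is a nonzerodivisor on $Q_F$, so $\partial\lambda_F$ is the Hilbert function of $Q_F/xQ_F$.
\end{proof}

Changing $F$ by an exceptional divisor changes its colength by the size of a socle. The following is a global version of the comparison of socle and colength used in \cite{HMQS}.

\begin{Lemma}\label{socle}
Let $F\leq G\leq F+nE$ be divisors over $X$, where $n$ is a positive integer.
\begin{enumerate}
\item For $C\leq m\leq k$ we have $0\leq(\lambda_G-\lambda_F)-(\lambda_G(m)-\lambda_F(m))\leq Cn\lambda_G/m$.
\item We have $\lambda_G-\lambda_F\leq Cn\beta_G$. In particular $\lambda_G\leq2\lambda_F+Cn^d$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Inserting intermediate divisors, we may assume $G\leq F+E_i$. Then $I(F)/I(G)$ is killed by the ideal of the point below $E_i$. For general $x$, the kernel of $Q_G/xQ_G\to Q_F/xQ_F$ is therefore killed by all linear forms. Let $\sigma_m$ be its dimension in degree $m$. Dividing $Q_G/xQ_G$ by this one graded piece and applying \ref{mac}, we get
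$$\sigma_m\leq\partial\lambda_G(m)-\partial\lambda_G(m+a)+\frac Cm\partial\lambda_G(m).$$
Summing over the degrees in $(m,k]$ proves (1).

Multiplication by a section of $aL$ vanishing at the point sends $I(F)((m-a)L)$ into $I(G)(mL)$. Since $\partial\lambda_F\geq0$, this gives
$$\lambda_G(m)-\lambda_F(m)\leq h^0(mL)-h^0((m-a)L)\leq Cm^{d-1}.$$
Now (2) follows from (1) with $m$ comparable to $\lambda_G^{1/d}$.
\end{proof}

\section{Reduction Steps}\label{sec-red}

\begin{Def}
A \emph{convex family} consists of effective divisors $F_t$, $t\geq0$, on one resolution dominating $Y$ and with finitely many components in all. We require that $H^0(kL-F_0)\neq0$, and that each coefficient is a continuous convex function of $t$ which vanishes for large $t$. We write $\lambda_t,\beta_t,v_t,v_t',\nu_t$ for the invariants of $F_t$ in degree $k$, and
$$w=\int_0^\infty v_t\,dt,\qquad \tau=w/V(kL).$$
The prime always denotes the derivative with respect to the degree.
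\end{Def}

The divisors $F_t$ decrease with $t$, and $kL-F_t$ is big for $t>0$. Assume $w>0$. Then $v_{2\tau}\leq V(kL)/2$, so \ref{volume}(2) shows that for $0<\eps\leq1$
\begin{equation}\label{nondeg}
V(kL-F_t)\geq\tfrac12(\eps/2)^dV(kL)\qquad\text{whenever }t\geq\eps\tau.
\end{equation}

\begin{Prop}\label{reduction}
If the embedding by $kL$ is not Chow stable, then there is a convex family with $w>0$ and
$$\int_0^\infty\Big(\nu_t+\frac\kappa2v_t'\Big)dt\leq-\frac{w}{Ck}.$$
In particular $\int_0^\infty\nu_t\,dt\leq-w/(Ck)$ and $\int_0^\infty\lambda_t\,dt\leq w$.
\end{Prop}

\begin{proof}
We recall Mumford's criterion \cite[Theorem 2.9 and Proposition 2.11]{Mum}. Take a basis $f_i$ of $H^0(kL)$ with integer weights $r_i\geq0$, the smallest of which is $0$ and not all of which are $0$. Let $N$ be the module generated by the $z^{r_i}f_i$ over the polynomial ring in $z$, and let $w_q$ be the colength of $N^q$ in $H^0(qkL)[z]$ for $q\gg0$. Chow stability means that for all such choices
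$$\lim_{q\to\infty}\frac{w_q}{q^{d+1}}<\frac{V(kL)}{h^0(kL)}\sum_ir_i.$$
Fix a weighted basis for which this fails.

Let $\cI\subseteq\cO_X[z]$ be the base ideal of $N$. It is homogeneous in $z$ and contains a power of $z$. Normalize its Rees valuations so that $z$ has value $1$. They have the form $\sum g_iz^i\mapsto\min_i(\xi_j(g_i)+i)$, where $\xi_j$ is either trivial or $c_j\operatorname{ord}_{\Gamma_j}$ for a prime divisor $\Gamma_j$ over $X$ and some $c_j>0$ \cite[Section 4]{BHJ}. Let $b_j$ be the value of $\cI$; it is $0$ when $\xi_j$ is trivial. On a resolution containing all the $\Gamma_j$, let $F_t$ be the least effective divisor whose coefficient along $\Gamma_j$ is at least $(b_j-t)/c_j$ for every $j$. Then
$$\overline{\cI^q}=\bigoplus_{i\geq0}I(qF_{i/q})z^i.$$
In particular $f_i\in H^0(kL-F_{r_i})$. So $(F_t)$ is a convex family and $\int\lambda_t\,dt\leq\sum r_i$.

The module $\bigoplus_qH^0(\overline{\cI^q}(qkL))$ is finite over $\bigoplus_qN^q$. In large degrees the quotient is killed by a fixed power of $z$, so its length in degree $q$ is $O(q^d)$. Hence $w_q/q^{d+1}$ tends to $w$ by dominated convergence. It follows that $w>0$ and, by \eqref{RR},
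$$\int_0^\infty\nu_t\,dt\leq\Big(\frac{h^0(kL)}{V(kL)}-1\Big)w\leq\Big(-\frac{d\kappa}{2k}+\frac C{k^2}\Big)w.$$
On the other hand $\int_{\tau/2}^\infty v_t\,dt\geq w/2$. So \eqref{deriv} and \eqref{nondeg} with $\eps=1/2$ give $\int_0^\infty v_t'\,dt\leq(d-4^{-d-1})w/k$. The two estimates prove the proposition.
\end{proof}

The local hypothesis disposes of the end of a convex family.

\begin{Prop}\label{local}
Suppose the local rings of $X$ at closed points are semistable. If a convex family satisfies $\partial\lambda_{F_t}(k)=0$ for all $t>T$, then $\int_T^\infty\nu_t\,dt\geq0$.
\end{Prop}

\begin{proof}
By continuity of the integral we may assume the hypothesis also holds for $t=T$. By \ref{mac}, for $t\geq T$ the function $\lambda_{F_t}(m)$ is constant for $m\geq k$. So $\cO_X/I(F_t)$ has finite length, equal to $\lambda_t$. For a positive integer $n$ consider the ideal
$$J=\bigoplus_{j\geq0}I(F_{T+j/n})z^j\subseteq\cO_X[z].$$
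Its colength is at most $\lambda_T+n\int_T^\infty\lambda_t\,dt$. By convexity, $J^q\subseteq\bigoplus_jI(qF_{T+j/(nq)})z^j$, so the colength of $J^q$ is at least
$$nq\int_T^\infty\big(h^0(qkL)-h^0(qkL-qF_t)\big)dt.$$
Thus the multiplicities of $J$ at the points of its support add up to at least $(d+1)!\,n\int_T^\infty v_t\,dt$. Apply semistability at each of these points, divide by $n$, and let $n\to\infty$.
\end{proof}

\section{Multiplicity Bounds on Smooth Varieties}\label{sec-smooth}

In this section $W$ is any smooth projective variety of dimension $n\geq1$. We fix a very ample divisor $H$ on $W$ such that $H-K_W$ is base point free, and put $c=n+2$.

To \emph{reduce modulo $p$} means to spread out finitely many given objects over a finitely generated $\mathbb Z$-algebra and pass to the geometric fiber over a general closed point. This preserves any finite list of numbers $h^0$, and $p$ can be taken as large as we like. On the fiber, $q$ denotes a large power of $p$, $\Fr$ is the $q$-th power Frobenius map, and $\cE=\Fr_*\cO_W$ is locally free of rank $q^n$. By duality,
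\begin{equation}\label{gg}
\cE^\vee(cH)=(\Fr_*\omega_W)((n+1)H)\otimes\cO(H-K_W).
\end{equation}
The first factor is $0$-regular by Serre vanishing, as in \cite{Kee}. Hence $\cE^\vee(cH)$ is globally generated, and there is an injection $\cE\to\cO(cH)^{q^n}$ that is an isomorphism near any prescribed finite set of points.

Reduction cannot decrease $V(D)$, and we can make the increase as small as we like. To see this we may assume that $D$ lies on $W$. The injection above shows that the volume of the reduction is at most $j^{-n}h^0(\lceil jD\rceil+cH)$ for every $j$. In characteristic zero this tends to $V(D)$, so it suffices to choose $j$ before reducing.

Our first bound compares powers with Frobenius powers, as in \cite{HMQS}. The idea behind its last term comes from the $F$-signature of pairs \cite{BST}. For an integral divisor $M$ on $W$ and an effective divisor $F$ over $W$, write $\lambda_F[M]=h^0(M)-h^0(M-F)$.

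\begin{Prop}\label{first}
Let $0\leq G\leq F$ be divisors over $W$. Suppose $F-G\leq\Delta$ for an effective $\mathbb Q$-divisor $\Delta$ on $W$ such that $\Delta\cdot H^{n-1}\leq1/4$ and $H-\Delta$ is ample. Then for every integral divisor $M$ on $W$,
$$V(M)-V(M-F)\leq\lambda_F[M+cH]-\tfrac12\big(\lambda_F[M-cH]-\lambda_G[M-cH]\big).$$
In particular $V(M)-V(M-F)\leq\lambda_F[M+cH]$ for every effective $F$.
\end{Prop}

\begin{proof}
We may reduce modulo $p$. Let $\fa\subseteq\fb\subseteq\cO_W$ be the ideals defined by $F$ and $G$. Choose $\cE\to\cO(cH)^{q^n}$ to be an isomorphism at the associated points of $\cO_W/\fa$. It stays injective modulo $\fa$. Since $\fa\cE(M)=\Fr_*(\fa^{[q]}(qM))$, we get
\begin{equation}\label{HK}
h^0(qM)-h^0(\fa^{[q]}(qM))\leq q^n\lambda_F[M+cH].
\end{equation}

Put $\cE'=\Fr_*\cO(-\lceil q\Delta\rceil)\subseteq\cE$. The sheaf $\cE'(cH)$ is $0$-regular by Serre vanishing, and so is globally generated. At any closed point, a local equation $g$ of $\lceil q\Delta\rceil$ has order at most $\lceil q\Delta\rceil\cdot H^{n-1}\leq q/2$. For general regular parameters $y_i$, the ideal $(g,y_2^q,\dots,y_n^q)$ then has colength at most $q^n/2$. So the image of $\cE'$ in each fiber of $\cE$ has dimension at least $\rho=\lceil q^n/2\rceil$. It follows that $\rho$ general sections of $\cE'(cH)$ define a map $\psi\colon\cO(-cH)^\rho\to\cE$ which is split injective at the associated points of $\cO_W/\fa$, and hence injective modulo $\fa$.

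As $F\leq G+\Delta$, the map $\psi$ sends $H^0(\fb(M-cH))^\rho$ into $H^0(qM-qF)$. The preimage of the subspace $H^0(\fa^{[q]}(qM))$ is $H^0(\fa(M-cH))^\rho$. Therefore
$$h^0(qM-qF)-h^0(\fa^{[q]}(qM))\geq\rho\big(\lambda_F[M-cH]-\lambda_G[M-cH]\big).$$
Subtract this from \eqref{HK}, divide by $q^n$, and let $q\to\infty$.
\end{proof}

We now look for the exact second order term. Assume $n\geq2$ and fix $\eta>0$. For the rest of this section, $m$ is a large integer and $D$ is a divisor over $W$ such that
\begin{equation}\label{size}
mH-D\text{ is linearly equivalent to an effective divisor},\qquad V(D)\geq\eta m^n.
\end{equation}
Implied constants may depend on $W$, $H$, $\eta$, and other data that are declared fixed. They do not depend on $m$, on $D$, or on the resolution carrying $D$. Put
$$\err(D)=m^{-1/2}\big(m^{n-1}+|V(D)-h^0(D)|\big).$$
By \ref{volume}(3), $s_D(B)=O(m^{n-1})$ for every fixed divisor $B$ on $W$. Taking $M\sim mH$ in \ref{first}, we see that the first condition in \eqref{size} alone implies
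\begin{equation}\label{crude}
h^0(D)\leq V(D)+O(m^{n-1}).
\end{equation}

\begin{Lemma}\label{linear}
Fix an effective $\mathbb Q$-divisor $B_0$ and an integral divisor $B$ on $W$. Then
$$h^0(D+B_0+B)=h^0(D+B_0)+s_D(B)+O(\err(D)).$$
\end{Lemma}

\begin{proof}
The only property of $B_0$ we use is $V(D)-h^0(D+B_0)\leq O(m^{1/2}\err(D))$. The conclusion passes this property on to $B_0+B$. So we may assume that $B$ or $-B$ is very ample.

Let $T=\lfloor\sqrt m\rfloor$. For integers $|j|\leq T$, the concavity of $V^{1/n}$ gives
$$V(D+B_0+jB)\leq V(D)\Big(1+\frac{s_D(B_0+jB)}{nV(D)}\Big)^n\leq V(D)+js_D(B)+O(m^{n-1}).$$
By \eqref{crude}, applied with $2m$, there is thus a constant $C_0$ such that
$$\psi(j)=V(D)+js_D(B)+C_0m^{n-1}-h^0(D+B_0+jB)$$
is nonnegative for $|j|\leq T$.

The function $\psi$ is concave. Indeed, the pullbacks of two general members $B_1,B_2$ of a very ample system have no common component, so $H^0(D'-B_1)\cap H^0(D'-B_2)=H^0(D'-B_1-B_2)$ inside $H^0(D')$ for every $D'$. A nonnegative concave function on the integers in $[-T,T]$ satisfies $|\psi(1)-\psi(0)|\leq\psi(0)/T$, which is the assertion.
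\end{proof}

\begin{Prop}\label{second}
We have $h^0(D)\leq V(D)-\frac12s_D(K_W)+O(m^{n-3/2})$.
\end{Prop}

\begin{proof}
Let $\sigma\colon Z\to W$ be the resolution carrying $D$, and put $D_0=\lfloor D\rfloor$. Let $\pi\colon W\to\mathbb P^n$ be given by $n+1$ general sections of $H$. Its ramification divisor $R\sim K_W+(n+1)H$ is the degeneracy locus of $n+1$ general sections of the bundle of $1$-jets of $H$, which is globally generated. So $R$ is normal by Bertini's theorem. Replacing $H$ by a fixed multiple, which only changes $\eta$, we may assume that $R$ is ample. Then it is connected, and hence integral. As the sections are general, $R$ does not contain the image of any exceptional divisor of $\sigma$. So $\sigma^*R$ is integral as well.

Reduce modulo a prime $p>\deg\pi$. We have $\Fr_*\cO_{\mathbb P^n}=\bigoplus_u\cO(-a_u)$, where $u$ runs over the $q^n$ vectors in $\{0,\dots,q-1\}^{n+1}$ for which $a_u=|u|/q$ is an integer. Here $0\leq a_u\leq n$. Each coordinate of $u$ is uniformly distributed, so the average of $a_u$ is $(n+1)(q-1)/(2q)$.

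The natural map $\pi^*\Fr_*\cO_{\mathbb P^n}\to\cE$ is an isomorphism away from $R$. At a general point of $R$, the map $\pi$ is $(y_1,\dots,y_n)\mapsto(y_1,\dots,y_{n-1},y_n^2)$ in formal coordinates. Compare the elements $y_n^{2j/q}$ with the elements $y_n^{j/q}$, for $0\leq j<q$. Exactly $(q-1)/2$ of the former carry an extra factor $y_n$. So near that point the cokernel is a free $\cO_R$-module of rank $q^{n-1}(q-1)/2$. Inclusions of vector bundles can be checked in codimension one. With $\cF=\bigoplus_u\cO(R-a_uH)$ we therefore have
$$\cE\subseteq\cF\subseteq\cE(R),$$
and $\cF/\cE$ has rank $\rho=(q^n+q^{n-1})/2$ on $R$.

By \eqref{gg} there is a map $\varphi\colon\cE(R)\to\cO(R+cH)^\rho$ whose restriction to the generic point of $R$ is injective on $\cF/\cE$. A section of $\sigma^*\cF(D_0)$ lies in $\sigma^*\cE(D_0)$ as soon as its image under $\varphi$ vanishes on $\sigma^*R$. Moreover $\sigma^*\cE$ is a subsheaf of $\Fr_*\cO_Z$. Hence
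$$h^0(qD_0)\geq\sum_uh^0(D+R-a_uH)-\rho\big(h^0(D+R+cH)-h^0(D+cH)\big).$$
The numbers $h^0$ on the right are those of characteristic zero, and the twists lie in finitely many fixed linear equivalence classes. Apply \ref{linear} to them, divide by $q^n$, and let $q\to\infty$. Since $R-\frac{n+1}2H-\frac12R\equiv\frac12K_W$, we obtain
$$V(D)\geq h^0(D)+\tfrac12s_D(K_W)-O(\err(D)).$$
If $V(D)-h^0(D)\geq|s_D(K_W)|$ there was nothing to prove. Otherwise $\err(D)=O(m^{n-3/2})$ by \eqref{crude}.
\end{proof}

On average, the same bound holds after adding a fractional boundary to $D$.

\begin{Cor}\label{log}
Fix a simple normal crossing divisor $\sum_{i=1}^rE_i$ on $W$ and $\eps>0$. There is a finite list $U$ of rational vectors in $[0,1)^r$, independent of $D$, such that each coordinate has average at least $\frac12-\eps$ and
$$\avg_{u\in U}h^0\Big(D+\sum_iu_iE_i\Big)\leq V(D)-\tfrac12s_D(K_W)+O(\err(D)).$$
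\end{Cor}

\begin{proof}
By Kawamata's covering theorem \cite[Theorem 1-1-1]{KMM} there is an abelian Galois cover $f\colon W'\to W$, with $W'$ smooth, whose ramification index along each $E_i$ is at least $1/\eps$. For each character $\chi$ of the Galois group choose a nonzero rational eigenfunction $g_\chi$. Its divisor is $f^*B_\chi$ for a numerically trivial $\mathbb Q$-divisor $B_\chi$. Along a prime divisor with ramification index $e$, the fractional parts of the coefficients of the $B_\chi$ are uniformly distributed on $\{0,\frac1e,\dots,\frac{e-1}e\}$. So if $\Theta$ is the average of $B_\chi-\lfloor B_\chi\rfloor$, then $K_{W'}=f^*(K_W+2\Theta)$.

The space $H^0(f^*D)$ contains $\bigoplus_\chi g_\chi H^0(D+B_\chi)$. Applying \ref{second} on $W'$ and dividing by $\deg f$ gives
$$\avg_\chi h^0(D+B_\chi)\leq V(D)-\tfrac12s_D(K_W)-s_D(\Theta)+O(m^{n-3/2}).$$
Let $u_{\chi,i}$ be the fractional part of the coefficient of $E_i$ in $B_\chi$. Then $B_\chi\geq\lfloor B_\chi\rfloor+\sum_iu_{\chi,i}E_i$, and the average of $\lfloor B_\chi\rfloor$ is numerically $-\Theta$. Use \ref{linear} to remove the integral twists $\lfloor B_\chi\rfloor$.
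\end{proof}

\section{Multiplicity Bounds on Varieties with Isolated Singularities}\label{sec-sing}

We return to $X$, and put $H=aL-E'$ and $c=d+2$. Fix a rational $\gamma\in(0,1)$ such that $\gamma L\cdot H^{d-1}\leq1/4$ and $H-\gamma L$ is ample on $Y$. We first prove bounds for one divisor, with errors measured by $\beta_F$, and then integrate them over a convex family.

\begin{Lemma}\label{Xfirst}
Let $F$ be an effective divisor over $X$.
\begin{enumerate}
\item Suppose $0\leq G\leq F$ and $F-G\leq\Delta$, where $\Delta$ is an effective $\mathbb Q$-divisor on $Y$ with $\Delta\equiv\gamma L$. Then
$$\nu_F+(\lambda_{F+cE'}-\lambda_{F-cE'})+C\lambda_F/k\geq\tfrac12(\lambda_F-\lambda_G).$$
\item For $m\geq C$ we have $\nu_F(m)\geq-C\lambda_F(m)^{1-1/d}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We may assume $F\neq0$. Then $\lambda_F\geq1$, and $\lambda_{F+cE'}\leq C\lambda_F$ by \ref{socle}. Proposition \ref{first} on $Y$, with $M=kL$, gives
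$$v_F\leq\lambda_{F+cE'}(k+ca)-\tfrac12\big(\lambda_{F-cE'}(k-ca)-\lambda_{G-cE'}(k-ca)\big).$$
By \ref{mac} the right side is at most $\lambda_{F+cE'}-\frac12(\lambda_{F-cE'}-\lambda_G)+C\lambda_F/k$, and (1) follows. For (2), take $G=F$, replace $k$ by $m$, and use \ref{socle}(2) and $\lambda_F(m)\leq Cm^d$.
\end{proof}

A general hyperplane section of $X$ is smooth. This lets us lower the degree at little cost.

\begin{Lemma}\label{slice}
Let $F$ be effective, let $C\leq m\leq k$, and suppose $H^0(mL-F)\neq0$. Then
$$\nu_F(m)\leq\nu_F+C\lambda_F/m.$$
If $d=2$ and $\partial\lambda_F(m)\leq m/2$, then also $av_F'(y)\leq\partial\lambda_F(m)$ for all $y>m$.
\end{Lemma}

\begin{proof}
Pass to a resolution on which the linear system $H^0(mL-F)\subseteq H^0(mL)$ has fixed part $G\geq F$ and free moving part $mL-G$. Let $S\in|aL|$ be general. By \ref{volume}(3), for $y>m$,
\begin{equation}\label{slope}
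av_F'(y)\leq\frac{(yL)^{d-1}\cdot S-(yL-G)^{d-1}\cdot S}{(d-1)!}.
\end{equation}
The right side is nondecreasing in $y$. The number $\partial\lambda_F(m)$ is the codimension of the restricted system in $H^0(S,mL)$, so it is at least $\lambda_{G|_S}[mL|_S]$.

Apply \ref{first} on $S$, with the very ample divisor $2aL|_S$ and $M=(m+a)L|_S$, and then apply \ref{mac}. We find that for $y\leq m+a$ the right side of \eqref{slope} is at most $(1+C/m)\partial\lambda_F(m)$. Thus
$$v_F(m+a)-v_F(m)\leq(1+C/m)\partial\lambda_F(m).$$
Sum this over the degrees $m,m+a,\dots,k-a$ and use $\partial\lambda_F(m)\leq C\lambda_F/m$ to get the first assertion.

If $d=2$, the right side of \eqref{slope} is $\deg G|_S$. Riemann-Roch on the curve $S$ gives $\lambda_{G|_S}[mL|_S]\geq\min\{\deg G|_S,\,m-C\}$, and the second assertion follows.
\end{proof}

Fix $\eps\in(0,1)$, and let $U$ be the list given by \ref{log} for $(Y,E)$. Constants written $C_\eps$ may depend on $\eps$, while constants written $C$ do not. For an effective divisor $F$ put $\mu_i=\lambda_F-\lambda_{F-E_i}$. By \ref{socle} we have $0\leq\mu_i\leq C\beta_F$.

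\begin{Prop}\label{level}
Let $F$ be effective with $kL-F$ big. Put
$$\delta=\begin{cases}\eps(\beta_F+|\nu_F|)+C_\eps&\text{if }V(kL-F)\geq\frac12(\eps/2)^dV(kL),\\ Ck^{d-1}&\text{otherwise.}\end{cases}$$
If $u\in\{0,1\}^r$ or $uE=\pm cE'$, then
\begin{equation}\label{levelA}
\Big|\lambda_F-\lambda_{F-uE}-\sum_iu_i\mu_i\Big|\leq\delta.
\end{equation}
Moreover,
\begin{equation}\label{levelB}
\avg_{u\in U}\lambda_{F-uE}\geq v_F-\frac\kappa2v_F'+\frac12\sum_i(A_i-1)\mu_i-\delta.
\end{equation}
\end{Prop}

\begin{proof}
By \ref{socle}, \ref{Xfirst}(2), and $v_F'\geq0$, both statements hold with $C(\beta_F+1)$ in place of $\delta$. So we may assume that we are in the first case, and that $\lambda_F$ is as large as we wish in terms of $\eps$.

Let $C_0$ be a large constant independent of $\eps$. Let $m$ be the least degree with $m\geq C_0\lambda_F^{1/d}/\eps$, unless this exceeds $k$, in which case put $m=k$. In either case $\lambda_F^{1/d}/C\leq m\leq C_\eps\lambda_F^{1/d}$. If $m<k$, then $\lambda_F(m)<h^0(mL)$ and $v_F(m)\leq C\lambda_F\leq V(mL)/2$. So in either case $D=mL-F$ satisfies \eqref{size} on $Y$, with $m$ replaced by a fixed multiple and with $\eta$ depending only on $\eps$.

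By \ref{Xfirst}(2) and \ref{slice} we have $|\nu_F(m)|\leq|\nu_F|+C\beta_F$. Hence
$$\err(D)\leq C_\eps m^{-1/2}(\beta_F+|\nu_F|).$$
Up to errors $C_\eps\err(D)$, Lemma \ref{linear} says that $\lambda_F(m)-\lambda_{F-uE}(m)=\sum u_is_D(E_i)$ for the integral vectors $u$ in the statement. With the same errors, \ref{log} and \eqref{RR} say that
$$\nu_F(m)-\avg_{u\in U}\big(\lambda_F(m)-\lambda_{F-uE}(m)\big)\geq-\frac\kappa2v_F'(m)+\frac12\sum_i(A_i-1)s_D(E_i).$$
This proves both statements in degree $m$, with total error at most $\frac\eps2(\beta_F+|\nu_F|)$ once $\lambda_F$ is large.

It remains to pass from $m$ to $k$ when $m<k$. By \ref{socle}(1), each difference $\lambda_F-\lambda_{F-uE}$ changes by at most $C\lambda_F/m$. By \ref{slice}, $\nu_F$ decreases by at most $C\lambda_F/m$. By \eqref{deriv}, $v_F'(m)\leq C\lambda_F/m$ and $v_F'(k)\geq0$. Since $\lambda_F/m\leq\eps\beta_F/C_0$, a large enough $C_0$ finishes the proof.
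\end{proof}

The coefficients $A_i-1$ in \eqref{levelB} can be negative. Convexity will improve them to $A_i$. Fix a convex family with $w>0$ and a number $T>0$. Let $\phi$ be the function that is $1$ on $[0,T]$, linear on $[T,2T]$, and $0$ on $[2T,\infty)$. Put $\Omega=\eps^{-4d-4}$ and
\begin{equation}\label{Xi}
\langle g\rangle=\int_0^\infty\phi(t)g_t\,dt,\qquad P=\int_0^{2T}\beta_t\,dt,\qquad \Xi=\eps\Big(P+\frac wk\Big)+T\beta_{\Omega T}+C_\eps T.
\end{equation}
The next proof uses a basis compatible with two filtrations, a device familiar from K-stability; see for instance \cite{AZ}.

\begin{Lemma}\label{convex}
Let $u^0,u^1\in[0,1]^r$ satisfy $u^1E=u^0E+E_i$, and put $u^\theta=(1-\theta)u^0+\theta u^1$ for $\theta\in[0,1]$. Then
$$\langle\lambda_{F_t-u^\theta E}\rangle\leq(1-\theta)\langle\lambda_{F_t-u^0E}\rangle+\theta\langle\lambda_{F_t-u^1E}\rangle+C\Xi.$$
\end{Lemma}

\begin{proof}
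The spaces $N^\theta_t=H^0(kL-F_t+u^\theta E)$ form an increasing filtration of $H^0(kL)$ for each $\theta$. Choose a basis $f_j$ compatible with both $N^0$ and $N^1$. Let $x_j$ and $y_j\leq x_j$ be the least values of $t\geq0$ for which $f_j\in N^0_t$ and $f_j\in N^1_t$, respectively. By the convexity of $F_t$, we have $f_j\in N^\theta_t$ for $t\geq(1-\theta)x_j+\theta y_j$. As $\phi$ is nonincreasing,
$$\langle\dim N^\theta-\dim N^0\rangle\geq\theta\sum_j(x_j-y_j)\phi(x_j),\qquad \langle\dim N^1-\dim N^0\rangle=\sum_j\int_{y_j}^{x_j}\phi(t)\,dt.$$
So it is enough to show that
$$\int_0^{2T}\sum_{j:\,y_j\leq t<x_j}\big(\phi(t)-\phi(x_j)\big)\,dt\leq C\Xi.$$
By \ref{socle}, the sum has at most $C\beta_t$ terms. Those with $x_j\leq t+\eps T$ are at most $\eps$, and contribute at most $C\eps P$ to the integral. The other terms are at most $1$, and their number is
$$n_t=\dim N^1_t/(N^1_t\cap N^0_{t+\eps T}).$$
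We claim that $n_t\leq C\beta_{\Omega T}+C_\eps$, which will finish the proof.

Let $\Sigma$ be the set of prime divisors along which the coefficient of $F_t-F_{t+\eps T}$ is smaller than that of $E_i$. Let $G$ and $G'$ be the parts of $F_t-u^1E$ and $F_{t+\eps T}-u^0E$ supported on $\Sigma$. A section in $N^1_t$ lies in $I(G)(kL)$, and it lies in $N^0_{t+\eps T}$ if and only if it lies in $I(G')(kL)$. Since $G\leq G'\leq G+E_i$, Lemma \ref{socle} gives
$$n_t\leq\lambda_{G'}-\lambda_G\leq C\beta_{G'}.$$
By convexity, along $\Sigma$ the family drops by less than $E_i$ in every later interval of length $\eps T$. Therefore $G'\leq F_{\Omega T}+\lceil\Omega/\eps\rceil E$, and $\lambda_{G'}\leq2\lambda_{\Omega T}+C_\eps$ by \ref{socle} again. This proves the claim.
\end{proof}

From now on $\mu_i$ and $\delta$ are the functions of $t$ attached to $F_t$.

\begin{Prop}\label{average}
If $\langle\nu\rangle\leq0$, then $\langle\delta\rangle\leq C\Xi$ and
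$$\Big\langle\nu+\frac\kappa2v'\Big\rangle\geq\frac12\sum_iA_i\langle\mu_i\rangle-C\Xi.$$
\end{Prop}

\begin{proof}
By \ref{Xfirst}(2) we have $|\nu_t|\leq\nu_t+C\beta_t$, so $\langle|\nu|\rangle\leq CP$. By \eqref{nondeg}, the second case in the definition of $\delta$ occurs only for $t<\eps\tau$, and contributes at most $C\eps\tau k^{d-1}\leq C\eps w/k$. This proves the first assertion.

Let $u\in U$. Apply \ref{convex} to one coordinate at a time to bound $\langle\lambda_{F_t-uE}\rangle$ by its values at the vertices of $[0,1]^r$. Then apply \eqref{levelA} at the vertices. The result is
$$\langle\lambda_{F_t-uE}\rangle\leq\langle\lambda\rangle-\sum_iu_i\langle\mu_i\rangle+C\Xi.$$
Each $u_i$ has average at least $\frac12-\eps$ over $U$, and $\eps\langle\mu_i\rangle\leq C\Xi$. Now compare with the integral of \eqref{levelB}.
\end{proof}

The error $\eps P$ in $\Xi$ may be much larger than $w/k$. We deal with this in two ways. The first, which we use for klt singularities, bounds $P$ in terms of the $\langle\mu_i\rangle$.

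\begin{Prop}\label{gain}
Suppose $\langle\nu\rangle\leq0$ and $\int_0^\infty\lambda_t\,dt\leq w$. Then for every $\vartheta\in(0,1)$,
$$\vartheta\int_0^T(\beta_t-\beta_T)\,dt\leq C\Big(\vartheta^dP+\sum_i\langle\mu_i\rangle+\frac wk+\Xi\Big).$$
\end{Prop}

\begin{proof}
Let $\Gamma_t$ be the left side of \ref{Xfirst}(1) for $F=F_t$. It is nonnegative, as we see by taking $G=F$. By \eqref{levelA} and \ref{average},
\begin{equation}\label{Gamma}
\int_0^T\Gamma_t\,dt\leq\langle\Gamma\rangle\leq C\Big(\sum_i\langle\mu_i\rangle+\frac wk+\Xi\Big).
\end{equation}

For $j\geq0$ put $t_j=4^{-j}T$, $l_j=\lambda_{t_j}$, and $b_j=\beta_{t_j}$. Suppose $l_{j+3}\neq0$, and let $m$ be the least degree with $h^0(mL)>l_{j+3}$. Then $m\leq k$ and $m\leq Cl_{j+3}^{1/d}$, and some member of $|mL|$ is at least $F_{t_{j+3}}$. Let $\Delta$ be $\gamma/m$ times this member, and put $h=\gamma(t_{j+2}-t_{j+3})/m$. For $t\geq t_{j+2}$, convexity gives
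$$F_t-F_{t+h}\leq\frac h{t_{j+2}-t_{j+3}}F_{t_{j+3}}\leq\Delta.$$
So $2\Gamma_t\geq\lambda_t-\lambda_{t+h}$ by \ref{Xfirst}(1). As $t_{j+2}+h\leq t_{j+1}$, integrating gives
$$2\int_{t_{j+2}}^{t_j}\Gamma_t\,dt\geq h(l_{j+1}-l_j)\geq\frac{t_j}C\cdot\frac{l_{j+1}-l_j}{l_{j+3}^{1/d}}.$$
The last fraction is at least $\vartheta(b_{j+1}-b_j)-\vartheta^db_{j+3}$. Indeed, if $l_{j+1}\geq\vartheta^dl_{j+3}$ it is at least $\vartheta(b_{j+1}-b_j)$, and otherwise $\vartheta b_{j+1}\leq\vartheta^db_{j+3}$. The resulting bound on the integral is also true when $l_{j+3}=0$. Summing over $j$,
$$C\int_0^T\Gamma_t\,dt\geq\vartheta\sum_jt_j(b_{j+1}-b_j)-\vartheta^d\sum_jt_jb_{j+3}.$$
The first sum equals $3\sum_{j\geq1}t_j(b_j-b_0)$, which is at least $\int_0^T(\beta_t-\beta_T)\,dt$. The second is at most $CP$. Now use \eqref{Gamma}.
\end{proof}

For surfaces we can instead extend \ref{local} to colengths of order $k^2$. This does not require the $A_i$ to be positive.

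\begin{Prop}\label{surface}
Suppose $d=2$ and the local rings of $X$ at closed points are semistable. There is $\eta>0$, independent of $k$, such that every convex family with $\lambda_T\leq\eta k^2$ satisfies $\int_T^\infty\nu_t\,dt\geq0$.
\end{Prop}

\begin{proof}
We use the following observation. Let $h$ be a nonincreasing integer valued function on a compact interval that vanishes at the right end, and let $g\leq h$ be continuous and convex. Then $\int(h-g)$ is at least half the length of the set where $h\geq1$. Indeed, on a maximal interval where $h=j\geq1$, we have $g\leq j$ at the left end and $g\leq j-1$ at the right end.

After shifting the family we may assume $T=0$. Let $k_1$ and $k_2$ be degrees within $a$ of $k/4$ and $k/2$. For $t\geq0$ and $y\in[k_1,k]$ put
$$g(t,y)=av_{F_t}'(y),\qquad h(t,y)=\partial\lambda_{F_t}(m)\quad\text{where }m\leq y<m+a.$$
If $\eta$ is small, then $(k_1-a)L-F_t$ has a section, so $yL-F_t$ is big. By \ref{mac} we have $h\leq C\eta k$. For small $\eta$, the same lemma then shows that the integer $h$ is nonincreasing in both variables, and \ref{slice} shows that $g\leq h$. The function $g$ is continuous. It is also convex: on a surface $s_D(L)$ is the intersection of $L$ with the positive part of the Zariski decomposition of $D$, and the positive part is superadditive.

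Since $\frac1a\int_{k_1}^kh\,dy=\lambda_{F_t}(k-a)-\lambda_{F_t}(k_1-a)$, Lemma \ref{Xfirst}(2) in degree $k_1$ gives
\begin{equation}\label{thin}
\nu_t\geq\frac1a\int_{k_1}^k(h-g)\,dy-C\sqrt\eta\,k.
\end{equation}
Let $T_1\leq T_2$ be the infima of the $t$ with $h(t,k)=0$ and with $h(t,k_2)=0$, respectively. Let $J$ be the integral of $h-g\geq0$ over $[0,T_2]\times[k_1,k]$. The observation applied in the variable $t$, for each $y\in[k_2,k]$, gives $J\geq kT_1/5$. Applied in the variable $y$, for each $t\in(T_1,T_2)$, it gives $J\geq k(T_2-T_1)/10$. Hence $J\geq kT_2/20$. For small $\eta$, \eqref{thin} now gives $\int_0^{T_2}\nu_t\,dt\geq0$. Proposition \ref{local} handles $t>T_2$.
\end{proof}

\section{Proof of the Main Theorems}\label{sec-main}

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (2) implies (3), and (3) implies (1) by \cite[Proposition 3.12]{Mum}. Assume (1). By \cite[Theorem A]{MS}, a normal $\mathbb Q$-Gorenstein semistable singularity in characteristic zero is log canonical. So all $A_i\geq0$.

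We choose $\eps$ small in terms of the constants $C$, and then $k$ large in terms of $\eps$. Suppose that the embedding by $kL$ is not Chow stable, and take the convex family given by \ref{reduction}. Call $T$ \emph{late} if $\int_{T'}^\infty\nu_t\,dt\geq0$ for all $T'\geq T$. A late $T$ is positive, since $\int_0^\infty\nu_t\,dt<0$.

Let $T$ be late, and use the notation \eqref{Xi}. The function $1-\phi$ is an average of the characteristic functions of $[T',\infty)$ for $T'\in[T,2T]$. Hence $\int(1-\phi)\nu_t\,dt\geq0$, and \ref{reduction} gives
$$\langle\nu\rangle\leq\Big\langle\nu+\frac\kappa2v'\Big\rangle\leq-\frac w{Ck}.$$
Combining this with \ref{average}, we see that for every late $T$
\begin{equation}\label{key}
\frac wk+\sum_iA_i\langle\mu_i\rangle\leq C\Xi.
\end{equation}
We reach a contradiction by choosing $T$ well. There are two cases.

\medskip
(1) Suppose $d=2$. Let $\eta$ be as in \ref{surface}, and let $T$ be the infimum of the $t$ with $\lambda_t\leq\eta k^2$. Then $T$ is late. We have $\lambda_t>\eta k^2$ for $t<T$, and $\int\lambda_t\,dt\leq w$. Therefore
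$$T\leq\frac{Cw}{k^2},\qquad P\leq2\int_0^T\beta_t\,dt\leq\frac{Cw}k,\qquad T\beta_{\Omega T}\leq T\Big(\frac w{\Omega T}\Big)^{1/2}\leq\frac{C\eps w}k.$$
So $\Xi\leq C\eps w/k$ for large $k$. This contradicts \eqref{key} when $\eps$ is small.

\medskip
(2) Suppose all $A_i>0$. Let $T_*$ be the infimum of the $t$ with $\lambda_t\leq\sqrt k$. For $t>T_*$, Lemma \ref{mac} gives $\partial\lambda_{F_t}(k)\leq C/\sqrt k<1$. So $T_*$ is late by \ref{local}. Put $\theta=1/(2d+2)$, and choose $T_0\geq T_*/2$ at which $t^\theta\lambda_t$ is at least half of its supremum over $t\geq T_*/2$. Then
\begin{equation}\label{decay}
\lambda_{sT_0}\leq2s^{-\theta}\lambda_{T_0}\quad\text{for }s\geq1,\qquad T_*\leq CT_0\lambda_{T_0}^{2d+2}k^{-d-1}.
\end{equation}

We first check that $\lambda_{T_0}$ is large. Since $T_*$ is late and $T_0\lambda_{T_0}\leq w$, Proposition \ref{reduction} and Lemma \ref{Xfirst}(2) give
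$$\frac w{Ck}\leq-\int_0^{T_*}\nu_t\,dt\leq CT_*k^{d-1}\leq\frac{Cw\lambda_{T_0}^{2d+1}}{k^2}.$$
Thus $\lambda_{T_0}^{2d+1}\geq k/C$. In particular $C_\eps\leq\eps\beta_{T_0}$ for large $k$.

Now take $T=8^{2d+2}T_0$, which is late. By \eqref{decay} we have $\beta_T\leq\beta_{T_0}/2$ and $\beta_{\Omega T}\leq\eps\beta_{T_0}$. Since $T_0\beta_{T_0}\leq P$, it follows that
$$\Xi\leq C\eps\Big(P+\frac wk\Big),\qquad P\leq C\int_0^{T_0}\beta_t\,dt\leq C\int_0^T(\beta_t-\beta_T)\,dt.$$
As $d\geq2$, we can fix $\vartheta$ in \ref{gain}, independently of $\eps$, so small that the term $\vartheta^dP$ is absorbed by the left side. Using \eqref{key} and $A_i>0$, we obtain
$$P+\frac wk\leq C\Big(\sum_i\langle\mu_i\rangle+\frac wk+\Xi\Big)\leq C\Xi\leq C\eps\Big(P+\frac wk\Big).$$
This is a contradiction when $\eps$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{examples}]
Following \cite{MS}, call a local ring $R$ of dimension $n$ \emph{Lech-stable} if $e(I)\leq n!\,\lambda(R/I)$ for all ideals $I$ of finite colength. If $x$ is a nonzerodivisor in the maximal ideal, then \cite[Lemma 2.6]{HSV} gives
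$$e(I)\leq e(I:x)+n\,e(IR/(x)),\qquad\lambda(R/I)=\lambda(R/(I:x))+\lambda(R/(I,x)).$$
By induction on the colength, $R$ is Lech-stable whenever $R/(x)$ is. In particular, Lech-stable rings are semistable. Regular local rings are Lech-stable by Lech's inequality, and Du Val singularities are Lech-stable by \cite[Theorem D]{MS}.

A compound Du Val singularity becomes Du Val modulo a regular sequence, so it is semistable. It is Gorenstein, and it is rational by \cite{Elk}, so it is klt. Now (1) follows from \ref{main}. Gorenstein terminal threefold singularities are isolated compound Du Val singularities by \cite{Reid}.

The singularity $\frac1n(1,1)$ is semistable for $n\leq6$ by \cite[Theorem D]{MS}. It has multiplicity $n$, so for $n\geq7$ the maximal ideal of $R[[z]]$ violates the defining inequality. Thus (2) also follows from \ref{main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AZ} H. Abban and Z. Zhuang, \emph{K-stability of Fano varieties via admissible flags}, Forum Math. Pi \textbf{10} (2022).

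\bibitem{BST} M. Blickle, K. Schwede, and K. Tucker, \emph{$F$-signature of pairs and the asymptotic behavior of Frobenius splittings}, Adv. Math. \textbf{231} (2012).

\bibitem{BFJ} S. Boucksom, C. Favre, and M. Jonsson, \emph{Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. \textbf{18} (2009).

\bibitem{BHJ} S. Boucksom, T. Hisamoto, and M. Jonsson, \emph{Uniform K-stability, Duistermaat-Heckman measures and singularities of pairs}, Ann. Inst. Fourier \textbf{67} (2017).

\bibitem{CL} H.-G. Chen and F. Liu, \emph{Asymptotic Lech bounds and Bertini flags}, arXiv:2610.17784.

\bibitem{Don} S. K. Donaldson, \emph{Scalar curvature and projective embeddings, I}, J. Differential Geom. \textbf{59} (2001).

\bibitem{Elk} R. Elkik, \emph{Singularit\'es rationnelles et d\'eformations}, Invent. Math. \textbf{47} (1978).

\bibitem{FKL} M. Fulger, J. Koll\'ar, and B. Lehmann, \emph{Volume and Hilbert function of $\mathbb R$-divisors}, Michigan Math. J. \textbf{65} (2016).

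\bibitem{Gie} D. Gieseker, \emph{Global moduli for surfaces of general type}, Invent. Math. \textbf{43} (1977).

\bibitem{HMQS} C. Huneke, L. Ma, P. H. Quy, and I. Smirnov, \emph{Asymptotic Lech's inequality}, Adv. Math. \textbf{372} (2020).

\bibitem{HSV} C. Huneke, I. Smirnov, and J. Validashti, \emph{A generalization of an inequality of Lech relating multiplicity and colength}, Comm. Algebra \textbf{47} (2019).

\bibitem{KMM} Y. Kawamata, K. Matsuda, and K. Matsuki, \emph{Introduction to the minimal model problem}, Adv. Stud. Pure Math. \textbf{10} (1987).

\bibitem{Kee} D. Keeler, \emph{Fujita's conjecture and Frobenius amplitude}, Amer. J. Math. \textbf{130} (2008).

\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem{Lech} C. Lech, \emph{Note on multiplicities of ideals}, Ark. Mat. \textbf{4} (1960).

\bibitem{Li} Z. Li, \emph{Chow stability of polarized K3 surfaces with ADE singularities}, arXiv:2611.17901.

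\bibitem{MS} L. Ma and I. Smirnov, \emph{Lech-Mumford constant and stability of local rings}, arXiv:2508.19893.

\bibitem{Mum} D. Mumford, \emph{Stability of projective varieties}, Enseign. Math. \textbf{23} (1977).

\bibitem{NW} V. Nguyen and K. Walters, \emph{Lech's inequality for the Buchsbaum-Rim multiplicity and mixed multiplicity}, arXiv:1912.01073.

\bibitem{Oda} Y. Odaka, \emph{The Calabi conjecture and K-stability}, Int. Math. Res. Not. (2012).

\bibitem{Reid} M. Reid, \emph{Minimal models of canonical $3$-folds}, Adv. Stud. Pure Math. \textbf{1} (1983).

\bibitem{Shah} J. Shah, \emph{Stability of two-dimensional local rings, I}, Invent. Math. \textbf{64} (1981).

\bibitem{WX} X. Wang and C. Xu, \emph{Nonexistence of asymptotic GIT compactification}, Duke Math. J. \textbf{163} (2014).

\end{thebibliography}

\end{document}
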